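\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=black}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\fold}{\mathrm{fold}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\title{Every Pattern-Matching Problem in Logarithmic Dimension\\ Has a Sublinear Cell-Probe Data Structure}
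\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of storing points $x_1,\dots,x_n$ so that, given a query $y$, one can count the points with $f(x_i,y)=1$. Known sublinear solutions exploit some structure of the predicate $f$, such as its geometry or a cheap communication protocol. We show that in the cell-probe model no structure is needed.

For \emph{every} predicate $f$ on points and queries of $c\log n$ bits, where $c$ is any constant, we give a deterministic, non-adaptive data structure that uses $O(n^{1.01})$ cells and returns the exact count after $n^{1-\Omega(1/\log c)}$ probes.

For Partial Match, the saving in the exponent of the best published data structures is $1/O(c\log c)$, and $1/O(\log c)$ is the saving of the best \emph{offline} algorithm. The same bound holds for exact nearest neighbor search under an arbitrary distance function. For simplex range counting on a polynomial grid in $\R^D$ we obtain $n^{1-\Omega(1/\log D)}$ probes, which for large $D$ is far below the $n^{1-\Theta(1/D)}$ bound of partition trees.

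The proof uses protocols whose error is confined to a fixed linear subspace. A majority vote over such protocols shrinks the subspace exponentially. This lets us shorten the query by a constant factor while reading only a polynomially small fraction of the data.
\end{abstract}

\tableofcontents

\section{Introduction}

Many search problems have the following form. A predicate $f:\{0,1\}^d\times\Y\to\{0,1\}$ is fixed in advance. We preprocess points $x_1,\dots,x_n\in\{0,1\}^d$, and on a query $y\in\Y$ we must compute
\begin{equation}\label{eq:count}
\big|\{\,i\in[n] : f(x_i,y)=1\,\}\big|,
\end{equation}
or at least decide whether it is zero. Range searching, near neighbor search and set containment are all of this kind. They are the basic examples of decomposable searching problems \cite{Ben79}. The standard hard case in high dimensions is the following.

\begin{definition}[Partial Match]
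The queries are the strings $y\in\{0,1,\star\}^d$, and $f(x,y)=1$ if $x_j=y_j$ whenever $y_j\neq\star$.
\end{definition}

Suppose that points and queries have $c\log n$ bits, for a large constant $c$. One can tabulate all answers in space $n^c$, or scan the dataset in time $n$. The \emph{curse of dimensionality} is the belief that little can be gained between these extremes \cite{BOR99}. Quantitatively, the question is how large $\delta(c)$ can be if we ask for space close to linear and query time $n^{1-\delta(c)}$.

\paragraph{Problem Status.}
For Partial Match, Chan \cite{Cha19} obtained $\delta=1/O(c\log c)$, and Gajulapalli, Golovnev, King and Saraogi \cite{GGKS26} matched this deterministically. Andoni, Jiang and Weinstein \cite{AJW25} gave a general framework that turns a sublinear communication protocol for $f$ under product distributions into a data structure. It yields $\delta=1/O(c\log^2c)$ for queries with $c\log n$ wildcards, even in much larger dimension. We are not aware of a better published worst-case bound, even when computation is free.

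The offline problem, Orthogonal Vectors, admits the much larger saving $1/O(\log c)$ \cite{AWY15,CW16}. In \cite{AJW25} it is shown that data-independent list-of-points structures have $\delta=O(1/\sqrt c)$, and this is offered as evidence that the online saving is polynomially small in $c$. Geometry gives a similar picture. With space $s$, partition trees answer simplex range queries in $\R^D$ in time about $n/s^{1/D}$ \cite{Mat93}. This is essentially optimal in the semigroup model \cite{Cha89} and, for reporting, on a pointer machine \cite{CR96}.

None of these upper bounds applies to a predicate without structure, such as a random one. It is natural to expect that for such a predicate the linear scan cannot be improved by a polynomial factor.

\subsection{Our results}

\paragraph{Our result 1: A data structure for every predicate.}
We show that this expectation is false in the cell-probe model \cite{Yao81}, where the cost of a query is the number of memory cells it reads. Every predicate admits the saving that the polynomial method achieves for offline Orthogonal Vectors.

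\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
Let $c\ge2$ be a constant and let $f:\{0,1\}^d\times\Y\to\{0,1\}$ be any predicate with $|\Y|\le n^c$ and $d=n^{o(1)}$. There is a deterministic, non-adaptive cell-probe data structure for \eqref{eq:count} with
\[
\text{space}~~s=O(n^{1.01})\qquad\text{and}\qquad\text{query time}~~t_q=n^{1-\Omega(1/\log c)}.
\]
The constant in the exponent is absolute.
\end{theorem}

Theorem~\ref{thm:main} also covers weighted sums and gives a tradeoff. For every small constant $\delta>0$, query time $n^{1-\delta}$ is possible with space $O(n^{1.01})+n\cdot|\Y|^{2^{-\Omega(1/\delta)}}$.

\paragraph{Our result 2: Partial Match, nearest neighbors and range searching.}
Theorem~\ref{thm:informal} improves on the bounds above for the structured predicates as well.

\begin{corollary}\label{cor:apps}
Each of the following problems has a deterministic cell-probe data structure with space $O(n^{1.01})$. Here $c,D\ge2$ and $a\ge1$ are integer constants.
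\begin{enumerate}
\item Counting the matches of a Partial Match query in dimension $c\log n$, with $t_q=n^{1-\Omega(1/\log c)}$.
\item Finding the exact $j$-th nearest neighbor of a query, for any given $j$ and any fixed distance function on $\{0,1\}^{c\log n}$, with $t_q=n^{1-\Omega(1/\log c)}$.
\item Simplex range counting for points and simplex vertices in the grid $[n^a]^D$, with $t_q=n^{1-\Omega(1/\log(aD))}$.
\end{enumerate}
\end{corollary}

By item 1, the list-of-points lower bound of \cite{AJW25} has no cell-probe analogue. Item 2 includes edit distance and Hamming distance. For the latter, the offline algorithm of \cite{ACW16} saves $1/\tilde O(\sqrt c)$. By item 3, the tradeoff $n/s^{1/D}$ does not hold in the cell-probe model for polynomially bounded coordinates and large $D$.

\paragraph{What we do not prove.}
Our bounds count probes. The query algorithm performs superlinear computation on the cells that it reads, so we obtain no word-RAM data structure. This is to be expected at this level of generality: comparable preprocessing and query \emph{time} for every $f$ given by a circuit would solve Circuit-SAT exponentially faster than exhaustive search. Also, our saving tends to zero as $c$ grows. We leave open whether an absolute $\delta>0$ is possible in the cell-probe model. Finally, we have not optimized constants, and the one in the exponent is about $10^{-15}$.

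\subsection{Technical Overview}\label{sec:overview}

The construction has two components: a protocol that shortens the query by a constant factor, and a way to iterate it without paying for the branching that it creates.

\subsubsection{Protocols Modulo a Subspace}

Over a prime field $\F$, write the answer as $\sum_\theta a_\theta(y)\theta(x)$, where each monomial $\theta$ uses the bits of a single point. Think of Alice as holding the data and Bob as holding $y$. Bob may read a short message of Alice that depends on $y$. It is far too short to tell him the values of all monomials.

We ask for something weaker. For each $\theta$ we build a matrix $E(x)$, with rows and columns indexed by queries, such that Bob's message determines row $y$, and every column of $\theta(x)\Id-E(x)$ lies in a fixed subspace $W$. Bob can then compute the $y$-th entry of $Ea_\theta$. This entry may differ from $\theta a_\theta(y)$ for every $y$. But the vector of all errors lies in $W$, so if $W$ is spanned by functions of shortened queries, the correction is a smaller problem of the same kind. There are three phases.

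\paragraph{Phase 1 (Shortening the query):}
Split the points into groups of $G=2^{16R}$, and call the position of a point in its group its \emph{class}. The subspace will depend only on the class. So the errors of all points of one class can be added up during preprocessing, and only about $G$ corrections are needed.

\paragraph{Phase 2 (Majority):}
Cut the query into $\kappa$ \emph{seeds} of $O(R)$ bits, and run a base protocol on each. We combine the $\kappa$ matrices by the majority polynomial, with tensor products in place of products. Since $\theta\in\{0,1\}$, every term of the resulting error contains an error factor in at least half of the seeds. The saving is therefore $2^{\Omega(\kappa R)}$, a fixed power of the number of queries, while the number of classes stays $G$.

\paragraph{Phase 3 (Base protocol):}
For a single seed we use a classical private information retrieval scheme. Alice's message is $2^R$ times shorter than her data. Each data bit is a signed sum of $2^R$ \emph{pieces}, associated with a set of $2^R$ seeds, and each piece is known at almost all of these seeds. The same holds for a product of a few pieces. We choose $W$ so that the few seeds that do not know the product can output zero. On its own this saves far less than the factor $G$ lost to the classes, which is why Phase 2 is needed.

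\subsubsection{Data Structures from Protocols}

After $L=O(\log c)$ rounds the query is short enough to tabulate all answers. Each round merges $G$ points into one larger point, so we need $G^L\le n$. This is the source of the exponent $1/\log c$.

One obstacle remains. After $i$ rounds the query has split into about $G^i$ subqueries, and we cannot afford a separate message for each. We avoid this by interleaving the seeds along the query string, finely in the first round and more coarsely in each later round. Each small part of a class then influences only a short interval of the string, and hence at most two seeds of any later round. As a result, a typical seed takes at most $2^{R/2}$ values over all $G^i$ subqueries, and all the corresponding messages together are still short.

\subsection{Further Discussion and Related Work}

\paragraph{Secret sharing and private information retrieval.}
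The base protocol is assembled from known ideas. The messages come from the cube scheme of Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS98}, in which a server answers for a whole Hamming ball of queries; see also \cite{BGKL03}. Storing the answers to all such queries is due to Beimel, Ishai and Malkin \cite{BIM04}. Pieces known to almost all parties form a replicated sharing \cite{ISN89}. Converting such a sharing to another code \cite{CDI05}, in order to evaluate low-degree polynomials at a high rate, is the method of Fosli, Ishai, Kolobov and Wootters \cite{FIKW22}. Our code is Siegel's \cite{Sie04}. What we add is the majority amplification of an error subspace, the resulting self-reduction of search problems, and the interleaving that allows it to be iterated.

\paragraph{Nonlinear data structures.}
Miltersen \cite{Mil93} showed that if the answers are random functions of the whole dataset, then the trivial data structures are essentially optimal. Theorem~\ref{thm:informal} shows that this fails for every problem of the form \eqref{eq:count}. A similar counting argument applies to random linear problems when the data structure is required to be linear \cite{DGW19}. Whether nonlinearity helps is a long-standing question \cite{JS11}; see Ko \cite{Ko25} for lower bounds against nonlinear preprocessing, and the recent preprint \cite{NG26} on nonlinear gates in circuits. Earlier examples where it helps are polynomial evaluation \cite{KU11} and index coding \cite{LS09}. Our data structure is nonlinear even when the problem is linear, because of the majority step. Free computation has also been used to obtain fast cell-probe data structures for Boolean matrix-vector multiplication \cite{LW17,CKL18}, by arguments specific to the Boolean semiring.

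\paragraph{Organization of the paper}
Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:protocols} builds the protocols, starting from Phase 3. Section~\ref{sec:reduction} iterates them to obtain a data structure. Section~\ref{sec:main} sets the parameters and proves Theorem~\ref{thm:informal} and Corollary~\ref{cor:apps}.

\section{Preliminary}\label{sec:prelim}

\paragraph{Notations.}
We write $[n]=\{1,\dots,n\}$, and $|\alpha|$ for the number of ones in a binary string $\alpha$. Logarithms are to base $2$. We fix a prime field $\F$ and the constants
\[
h=2^{16},\qquad \eta=\frac1{80h}.
\]
Vectors in $\F^Y$ are identified with functions $Y\to\F$. The data variables take values in $\{0,1\}$, so we replace every polynomial in them by its multilinear form. This neither raises the degree nor introduces new variables. A monomial, including the constant monomial $1$, takes values in $\{0,1\}$.

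\subsection{Data structure problems}

A cell-probe data structure with space $s$ maps the dataset to $s$ cells of $O(\log n)$ bits. The query algorithm knows the problem and the query, and reads at most $t_q$ cells. It is \emph{non-adaptive} if the addresses depend only on the query. Each of our cells holds one element of $\F$. We use the following class of problems, which is closed under our reduction.

\begin{definition}[Block problem]\label{def:block}
Let $x\in\{0,1\}^N$ be cut into consecutive \emph{blocks} of $B$ variables. A \emph{$(\Lambda,B,k)$-problem} asks, for a query $y\in\{0,1\}^\Lambda$, for the value
\[
A(y,x)=\sum_\theta a_\theta(y)\,\theta(x).
\]
Here $\theta$ ranges over the monomials of degree at most $k$ whose variables all lie in one block, and the $a_\theta:\{0,1\}^\Lambda\to\F$ are arbitrary fixed functions.
\end{definition}

\subsection{Communication model}

\begin{definition}[Protocol modulo a subspace]\label{def:protocol}
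Alice holds a Boolean vector $v$, and Bob holds an element $y$ of a finite set $Y$. Bob receives a message $\mu_y(v)$. Let $\theta$ be a function of $v$ and let $W\subseteq\F^Y$ be a subspace. A \emph{degree-$k$ protocol for $\theta$ modulo $W$} is a $Y\times Y$ matrix $E(v)$, whose entries are polynomials of degree at most $k$, with the following properties.
\begin{itemize}
\item {\bf Locality.} For every $y$, row $y$ of $E(v)$ is a function of $\mu_y(v)$.
\item {\bf Error.} For every $v$, every column of $\theta(v)\Id-E(v)$ lies in $W$.
\end{itemize}
\end{definition}

\subsection{A locally computable code}

We need Siegel's construction of highly independent hash functions \cite{Sie04}. We include the proof for our parameters.

\begin{lemma}[Local interpolation]\label{lem:siegel}
Let $r\ge200$ be a multiple of $10$. There are maps $\gamma_1,\dots,\gamma_{100}:\{0,1\}^r\to\{0,1\}^{0.9r}$ such that the space
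\[
U=\Big\{\sum_{u=1}^{100}\phi_u\circ\gamma_u \;:\; \phi_u:\{0,1\}^{0.9r}\to\F\Big\}
\]
has the following property. For every $T\subseteq\{0,1\}^r$ with $|T|\le2^{0.85r}$, every function $T\to\F$ extends to an element of $U$.
\end{lemma}

\begin{proof}
Choose the maps uniformly and independently. Say that $\gamma_u$ \emph{isolates} $\alpha\in T$ if no other element of $T$ has the same image. Fix $T$ of size $t$, where $2\le t\le2^{0.85r}$, and reveal the values of $\gamma_u$ on $T$ in order. If $\gamma_u$ isolates no element, then at least $t/2$ of the values repeat an earlier one. Each value does so with conditional probability at most $t/2^{0.9r}\le2^{-0.05r}$. So this event has probability at most $2^t\cdot2^{-0.025rt}\le2^{-0.02rt}$, and it occurs for all $100$ maps with probability at most $2^{-2rt}$. There are at most $2^{rt}$ sets of size $t$, and $\sum_{t\ge2}2^{-rt}<1$. Hence we can fix the maps so that in every nonempty set of size at most $2^{0.85r}$, some $\gamma_u$ isolates some $\alpha$.

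Now induct on $|T|$. Interpolate the given function on $T\setminus\{\alpha\}$. Then change the single value $\phi_u(\gamma_u(\alpha))$ to obtain the right value at $\alpha$. This affects no other element of $T$.
\end{proof}

\section{Protocols}\label{sec:protocols}

We now carry out the three phases of Section~\ref{sec:overview} in reverse order, ending with Theorem~\ref{thm:round}. Throughout this section $R=mr$, where $m\ge1$ is an integer and $r\ge200$ is a multiple of $10$. The maps $\gamma_u$ and the space $U$ are those of Lemma~\ref{lem:siegel}.

\subsection{Phase 3: Base protocol for one seed}

\paragraph{Seeds and classes.}
A \emph{seed} is a binary matrix $z$ with $R$ rows and $h$ columns. Let $Z$ be the set of all $2^{hR}$ seeds, and let $\Delta(z,w)$ be the number of rows in which $z$ and $w$ differ. A \emph{class} is an element $b=(b_1,\dots,b_R)$ of $\cC=[h]^R$. There are $G=2^{16R}$ classes.

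A class $b$ marks one bit in every row of a seed. Let $\beta_b(z)=(z_{1,b_1},\dots,z_{R,b_R})$ be the marked bits. A \emph{$b$-tile} is a set of $2^R$ seeds obtained by fixing all unmarked bits. For each $b$, the $b$-tiles partition $Z$.

\paragraph{Shares.}
For $v\in\F^{\cC}$ and $w\in Z$ put
\[
\widehat v(w)=\sum_{b\in\cC}v_b\prod_{j=1}^Rw_{j,b_j}.
\]
Let $V_z$ be the span of the linear forms $v\mapsto\widehat v(w)$ with $\Delta(z,w)\le7R/8$, and fix a basis of $V_z$. The \emph{share} $\sh_z(v)$ is the list of values of this basis at $v$. It determines $\widehat v(w)$ whenever $\Delta(z,w)\le7R/8$.

\begin{lemma}[Shares]\label{lem:shares}
\leavevmode
\begin{enumerate}
\item Every share $\sh_z(v)$ consists of at most $G/2^R$ field elements.
\item For every class $b$ and every $b$-tile $\tau$, we have $v_b=\sum_{w\in\tau}(-1)^{R-|\beta_b(w)|}\,\widehat v(w)$.
\end{enumerate}
\end{lemma}

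\begin{proof}
{\bf Size.} The coefficient vector of the form $v\mapsto\widehat v(w)$ is the tensor product of the rows of $w$. Fix a set $J$ of $\lfloor7R/8\rfloor$ rows. The seeds $w$ that agree with $z$ outside $J$ give forms in a space of dimension at most $h^{|J|}\le2^{14R}$. There are at most $2^R$ sets $J$, so $\dim V_z\le2^{15R}=G/2^R$.

{\bf Reconstruction.} Within $\tau$, row $j$ takes two values, whose difference is the unit vector at position $b_j$. So the signed sum of the tensor products of the rows is the tensor product of these unit vectors. This is the coefficient vector of $v\mapsto v_b$.
\end{proof}

\paragraph{Folding.}
Cut the rows of a seed into $m$ \emph{digits} $z[1],\dots,z[m]$ of $r$ rows each, and write each digit as a string of $hr$ bits. Cut a class in the same way into \emph{class digits} $b[1],\dots,b[m]\in[h]^r$. The class digit $b[\sigma]$ marks $r$ bits of $z[\sigma]$.

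For $u\in[100]$, to \emph{fold $z[\sigma]$ by $(b[\sigma],u)$} is to delete its marked bits $\alpha\in\{0,1\}^r$ and append $\gamma_u(\alpha)$. This shortens the digit by $r/10$ bits. Folding by $(b[\sigma],0)$ leaves the digit unchanged.

A \emph{pattern} is an array with entries in $\{0,\dots,100\}$, and its \emph{weight} is its number of nonzero entries. For a pattern $\pi$ indexed by $[m]$, let $\fold_{b,\pi}(z)$ be the result of folding each $z[\sigma]$ by $(b[\sigma],\pi_\sigma)$. Define
\[
W_b=\operatorname{span}\big\{\phi\circ\fold_{b,\pi}\;:\;\pi\text{ has weight at least }m/2,\ \phi\text{ arbitrary}\big\}\subseteq\F^Z.
\]

\paragraph{Protocol.}
Alice holds a \emph{group} of $G$ blocks of $B$ bits, with the blocks indexed by the classes. We write it as $v=(v^1,\dots,v^B)$ with $v^a\in\{0,1\}^{\cC}$, so that block $b$ is $(v^1_b,\dots,v^B_b)$. Bob holds a seed $z$ and receives
\[
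\sh_z(v)=\big(\sh_z(v^1),\dots,\sh_z(v^B)\big).
\]
Let $\theta=v_b^{a_1}\cdots v_b^{a_k}$ be a monomial in block $b$, with $1\le k\le2^{0.03r}$. The matrix $E$ is block diagonal, with one diagonal block $E_\tau$ for each $b$-tile $\tau$. We identify $\tau$ with $(\{0,1\}^r)^m$ through $\beta_b$. Under this identification $\Delta$ is the Hamming distance.
\begin{enumerate}
\item For $\bw=(w^1,\dots,w^k)\in\tau^k$, let
\[
\theta_{\bw}=\prod_{i=1}^k(-1)^{R-|\beta_b(w^i)|}\,\widehat{v^{a_i}}(w^i).
\]
\item For $\sigma\in[m]$, let $T_{\bw,\sigma}\subseteq\{0,1\}^r$ be the set of strings at distance more than $3r/4$ from the $\sigma$-th component of some $w^i$. With $H$ the binary entropy, $H(1/4)<0.82$, so
\[
|T_{\bw,\sigma}|\le k\cdot2^{H(1/4)r}\le2^{0.85r}.
\]
\item Apply Lemma~\ref{lem:siegel} column by column to choose a $2^r\times2^r$ matrix $P_{\bw,\sigma}$ whose columns lie in $U$, and which agrees with $\Id$ on the rows in $T_{\bw,\sigma}$. It does not depend on $v$.
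\item For $S\subseteq[m]$, let $M_{\bw,S}$ be the tensor product whose $\sigma$-th factor is $P_{\bw,\sigma}$ if $\sigma\in S$, and $\Id-P_{\bw,\sigma}$ otherwise. Set
\[
E_\tau=\sum_{\bw\in\tau^k}\theta_{\bw}\sum_{|S|<m/2}M_{\bw,S}.
\]
\end{enumerate}
For the constant monomial we take $E=\Id$.

\begin{lemma}[Base protocol]\label{lem:base}
For every monomial $\theta$ of degree $k\le2^{0.03r}$ in block $b$, the matrix $E$ is a degree-$k$ protocol for $\theta$ modulo $W_b$, with messages $\sh_z(v)$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, each $\theta_{\bw}$ is a product of $k$ linear forms, so the entries of $E$ have degree at most $k$.

{\bf Locality.} Let $z\in\tau$, and suppose that row $z$ of $M_{\bw,S}$ is nonzero, where $|S|<m/2$. The matrix $\Id-P_{\bw,\sigma}$ vanishes on the rows in $T_{\bw,\sigma}$. So for every $\sigma\notin S$, the $\sigma$-th component of $z$ lies outside $T_{\bw,\sigma}$. Hence for every $i\in[k]$,
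\[
\Delta(z,w^i)\le|S|\,r+(m-|S|)\,\frac{3r}4\le\frac{7R}8.
\]
Thus $\sh_z(v)$ determines $\theta_{\bw}$. This holds for every $\bw$ that contributes to row $z$, so $\sh_z(v)$ determines the row.

{\bf Error.} Lemma~\ref{lem:shares} gives $\theta=\sum_{\bw}\theta_{\bw}$, and we have $\sum_{S\subseteq[m]}M_{\bw,S}=\Id$. Therefore
\[
\theta\,\Id-E_\tau=\sum_{\bw\in\tau^k}\theta_{\bw}\sum_{|S|\ge m/2}M_{\bw,S}.
\]
Take a column of $M_{\bw,S}$ with $|S|\ge m/2$, and extend it by zero from $\tau$ to $Z$. It has the form
\[
z\longmapsto 1_{z\in\tau}\cdot\prod_{\sigma=1}^m\psi_\sigma(\alpha_\sigma),
\]
where $\alpha_\sigma$ is the string of marked bits of $z[\sigma]$, and $\psi_\sigma\in U$ for $\sigma\in S$. The factor $1_{z\in\tau}$ depends only on the unmarked bits, which folding keeps. For each $\sigma\in S$, expand $\psi_\sigma$ as a sum of functions of $\gamma_u(\alpha_\sigma)$ over $u\in[100]$. Every resulting term is a function of $\fold_{b,\pi}(z)$ for a pattern $\pi$ with support $S$. So the column lies in $W_b$.
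\end{proof}

\subsection{Phase 2: Amplification by majority}

Bob now holds $\kappa$ seeds $y=(z^1,\dots,z^\kappa)\in Z^\kappa$. For a pattern $\pi$ indexed by $[\kappa]\times[m]$, let $\fold_{b,\pi}(y)$ be the result of folding each digit $z^t[\sigma]$ by $(b[\sigma],\pi_{t,\sigma})$. Let $\Pi$ be the set of such patterns of weight at least $\kappa m/8$, and define
\[
\cW_b=\operatorname{span}\big\{\phi\circ\fold_{b,\pi}\;:\;\pi\in\Pi,\ \phi\text{ arbitrary}\big\}\subseteq\F^{Z^\kappa}.
\]

\paragraph{Protocol.}
Fix a set $\cA\subseteq[\kappa]$ of \emph{active} seeds with $|\cA|\ge\kappa/2$. Bob receives $\sh_{z^t}(v)$ for all $t\in\cA$. Let $E$ be the base protocol for $\theta$. For $S\subseteq\cA$, let $N_S$ be the $\kappa$-fold tensor product whose $t$-th factor is
\[
E\ \text{ if }t\in S,\qquad \Id-E\ \text{ if }t\in\cA\setminus S,\qquad \Id\ \text{ if }t\notin\cA.
\]
Set
\[
\cE=\sum_{S\subseteq\cA,\ |S|\ge|\cA|/2}N_S.
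\]

\begin{lemma}[Majority protocol]\label{lem:maj}
For every monomial $\theta$ of degree $k\le2^{0.03r}$ in block $b$, the matrix $\cE$ is a degree-$\kappa k$ protocol for $\theta$ modulo $\cW_b$, with messages $(\sh_{z^t}(v))_{t\in\cA}$.
\end{lemma}

\begin{proof}
{\bf Degree and locality.} An entry of $N_S$ is a product of $\kappa$ polynomials of degree at most $k$. Row $y$ of $N_S$ is determined by the rows $z^t$ of $E$ with $t\in\cA$, and hence by Bob's message.

{\bf Error.} Fix $v$. We claim that $\theta(v)\Id-\cE$ is a signed sum of tensor products, each having at least $|\cA|/2$ factors whose columns lie in $W_b$.
\begin{itemize}
\item If $\theta(v)=0$, then by Lemma~\ref{lem:base} the columns of $E$ lie in $W_b$. Every term of $\cE$ has at least $|\cA|/2$ factors equal to $E$.
\item If $\theta(v)=1$, then the columns of $\Id-E$ lie in $W_b$. Since $\sum_{S\subseteq\cA}N_S=\Id$, we have $\Id-\cE=\sum_{|S|<|\cA|/2}N_S$. Every term has more than $|\cA|/2$ factors equal to $\Id-E$.
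\end{itemize}
A column of such a tensor product is a function $\prod_t\psi_t(z^t)$ in which at least $\kappa/4$ of the $\psi_t$ lie in $W_b$. Expand each of these using the definition of $W_b$. Every resulting term is a function of $\fold_{b,\pi}(y)$ for a pattern $\pi$ of weight at least $(\kappa/4)(m/2)$. So the column lies in $\cW_b$.
\end{proof}

\subsection{Phase 1 and Overall Protocol: Shortening the query}

Let $x\in\{0,1\}^N$ be cut into blocks of $B$ variables, and suppose that $BG$ divides $N$. Form groups of $G$ consecutive blocks, and index the blocks of each group by $\cC$. Let $\Sh^B_z(x)$ be the list of the shares $\sh_z$ of all groups. By Lemma~\ref{lem:shares}, its length in field elements is
\begin{equation}\label{eq:sharesize}
|\Sh^B_z(x)|\le\frac N{BG}\cdot B\cdot\frac G{2^R}=\frac N{2^R}.
\end{equation}
The map $\Sh^B_z$ does not depend on the problem being solved.

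\paragraph{Layout of the query.}
We read a string $y\in\{0,1\}^{\kappa hR}$ as $\kappa$ seeds in an interleaved order. The string consists of $m$ consecutive \emph{strips}, and strip $\sigma$ is
\[
z^1[\sigma]\;z^2[\sigma]\;\cdots\;z^\kappa[\sigma].
\]
The string $\fold_{b,\pi}(y)$ lists the folded digits in the same order. The position of each folded digit depends only on $\pi$. For $\pi\in\Pi$, the length $\Lambda_\pi$ of the folded string satisfies
\begin{equation}\label{eq:shorter}
\Lambda_\pi\le\kappa hR-\frac{\kappa m}8\cdot\frac r{10}=(1-\eta)\,\kappa hR.
\end{equation}

\begin{theorem}[One round]\label{thm:round}
Let $A$ be a $(\kappa hR,B,k)$-problem on $N$ variables, where $k\le2^{0.03r}$ and $BG$ divides $N$. Let $\cA\subseteq[\kappa]$ with $|\cA|\ge\kappa/2$. Then there are a function $\Loc$ and, for each $b\in\cC$ and $\pi\in\Pi$, a $(\Lambda_\pi,BG,\kappa k)$-problem $A_{b,\pi}$, such that for all $x$ and $y$,
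\[
A(y,x)=\Loc\Big(y,\big(\Sh^B_{z^t}(x)\big)_{t\in\cA}\Big)+\sum_{b\in\cC}\sum_{\pi\in\Pi}A_{b,\pi}\big(\fold_{b,\pi}(y),x\big).
\]
\end{theorem}

\begin{proof}
Write $A(\cdot,x)=\sum_\theta\theta(x)\,a_\theta$ with $a_\theta\in\F^{Z^\kappa}$. Each monomial $\theta$ belongs to a block, and so has a group and a class $b(\theta)$. We assign the constant monomial to the first block. Let $\cE_\theta$ be the protocol of Lemma~\ref{lem:maj} for $\theta$, run on its group. Then
\[
A(\cdot,x)=\sum_\theta\cE_\theta(x)\,a_\theta+\sum_\theta\rho_\theta(x),\qquad\text{where}\quad\rho_\theta(x)=\big(\theta(x)\Id-\cE_\theta(x)\big)a_\theta.
\]

{\bf Local part.} The $y$-th entry of the first sum depends on $x$ only through row $y$ of the matrices $\cE_\theta(x)$. These rows are determined by the shares $\Sh^B_{z^t}(x)$ with $t\in\cA$. This defines $\Loc$.

{\bf Remainder.} The vector $\rho_\theta(x)$ is a polynomial of degree at most $\kappa k$ in the variables of one group. Write it in multilinear form as $\sum_{\theta'}\theta'(x)\,a_{\theta,\theta'}$, with $a_{\theta,\theta'}\in\F^{Z^\kappa}$. By Lemma~\ref{lem:maj}, $\rho_\theta(x)\in\cW_{b(\theta)}$ for every Boolean $x$. By M\"obius inversion, each $a_{\theta,\theta'}$ is a signed sum of such values, so it also lies in $\cW_{b(\theta)}$. Hence there are functions $\phi_{\theta,\theta',\pi}$ with
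\[
a_{\theta,\theta'}=\sum_{\pi\in\Pi}\phi_{\theta,\theta',\pi}\circ\fold_{b(\theta),\pi}.
\]
Define
\[
A_{b,\pi}(y',x)=\sum_{\theta:\,b(\theta)=b}\ \sum_{\theta'}\phi_{\theta,\theta',\pi}(y')\,\theta'(x).
\]
Each $\theta'$ has degree at most $\kappa k$ and lies in one group, which is a block of $BG$ consecutive variables. So $A_{b,\pi}$ is a $(\Lambda_\pi,BG,\kappa k)$-problem, and the identity follows.
\end{proof}

\section{Reduction from Protocols to Data Structures}\label{sec:reduction}

We now apply Theorem~\ref{thm:round} for $L$ rounds. All rounds use the same $R$, and hence the same sets $Z$ and $\cC$. The digits get longer from round to round.

\paragraph{Parameters.}
Let $L\ge1/\eta$, $\kappa_0\ge128L$ and $d\ge1$ be integers. Let $r_0$ be a multiple of $10$ with
\begin{equation}\label{eq:degree}
d\,\kappa_0^L\le2^{0.03r_0}.
\end{equation}
Since $\kappa_0\ge128$, this forces $r_0\ge200$. Put
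\[
R=r_0\kappa_0^L,\qquad r_i=r_0\kappa_0^i,\qquad m_i=\kappa_0^{L-i},\qquad \kappa_{i+1}=\max\big\{128L,\ \lceil(1-\eta)\kappa_i\rceil\big\}.
\]
Then $R=m_ir_i$ and $128L\le\kappa_i\le\kappa_0$. Since $128L\eta\ge1$, induction on $i$ gives
\begin{equation}\label{eq:kappa}
\kappa_i\le(1-\eta)^i\kappa_0+128L.
\end{equation}
Round $i$, for $0\le i<L$, uses Section~\ref{sec:protocols} with $(m,r,\kappa)=(m_i,r_i,\kappa_i)$. Let $\Pi_i$ be its set of patterns. As $\sum_{i<L}\kappa_im_i\le2\kappa_0^{L+1}$, we have
\[
\prod_{i<L}|\Pi_i|\le P:=101^{2\kappa_0^{L+1}}.
\]
The number $P$ depends only on $\kappa_0$ and $L$.

\paragraph{Subqueries.}
A \emph{node} at level $i$ is a pair $(\bb,\bpi)$, where $\bb=(b^0,\dots,b^{i-1})\in\cC^i$ and $\bpi=(\pi^0,\dots,\pi^{i-1})$ with $\pi^j\in\Pi_j$. Its children extend both sequences by one term. The nodes at level $L$ are the \emph{leaves}.

A query $y\in\{0,1\}^{\kappa_0hR}$ gives a \emph{subquery} $y_{\bb,\bpi}\in\{0,1\}^{\kappa_ihR}$ at every node of level $i$. At the root it is $y$. To pass to a child, apply $\fold_{b^i,\pi^i}$ and append zeros up to length $\kappa_{i+1}hR$. This is possible by \eqref{eq:shorter}.

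The next lemma is the reason for the interleaved layout.

\begin{lemma}[Most seeds take few values]\label{lem:few}
For every $i<L$ and every $\bpi=(\pi^0,\dots,\pi^{i-1})$ there is a set $\cA_{\bpi}\subseteq[\kappa_i]$ of size at least $\kappa_i/2$ with the following property. For every query $y$ and every $t\in\cA_{\bpi}$, the $t$-th seed of $y_{\bb,\bpi}$ takes at most $2^{R/2}$ values as $\bb$ ranges over $\cC^i$.
\end{lemma}

\begin{proof}
{\bf Each class digit influences a short interval.} We claim that for every $j<i$ and $\sigma\in[m_j]$ there is an interval of at most $hr_i$ positions, depending only on $j,\sigma,\bpi$, such that changing only the class digit $b^j[\sigma]$ never changes $y_{\bb,\bpi}$ outside this interval.

The claim is vacuous for $i=0$. Assume it at level $i$, and pass to level $i+1$. Each digit is folded separately, and the position of its image depends only on $\pi^i$.
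\begin{itemize}
\item A new class digit $b^i[\sigma]$ is used only to fold strip $\sigma$. The image of this strip is an interval of length at most $\kappa_ihr_i\le hr_{i+1}$.
\item The interval of an older class digit has length at most $hr_i$, which is the length of a digit at level $i$. So it is contained in at most two consecutive digits. Their images form an interval of length at most $2hr_i\le hr_{i+1}$.
\end{itemize}
This proves the claim.

{\bf Averaging.} Say that a class digit \emph{touches} seed $t$ at level $i$ if its interval meets a digit of that seed. By the claim, each class digit touches at most two seeds. The class digit $b^j[\sigma]\in[h]^{r_j}$ consists of $16r_j$ bits, and all class digits together have $16Ri\le16RL$ bits. Let the \emph{load} of a seed be the total number of bits in the class digits that touch it. The loads sum to at most $32RL$. So at most $64L\le\kappa_i/2$ seeds have load above $R/2$.

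Let $\cA_{\bpi}$ consist of the other seeds, and fix $y$ and $t\in\cA_{\bpi}$. The class digits that do not touch seed $t$ can be changed, one at a time, without changing it. So seed $t$ is a function of at most $R/2$ bits of $\bb$.
\end{proof}

\begin{theorem}[Data structure for block problems]\label{thm:reduction}
With the parameters above, let $N$ be a multiple of $dG^L$. Every $(\kappa_0hR,d,d)$-problem $A$ on $N$ variables has a deterministic, non-adaptive data structure with
\[
s\le L\,2^{hR}N+P\,G^L\,2^{\kappa_LhR}
\qquad\text{and}\qquad
t_q\le P\,L\,\kappa_0\,\frac N{2^{R/2}}+P\,G^L.
\]
\end{theorem}

\begin{proof}
We attach to each node at level $i$ a $(\kappa_ihR,\,dG^i,\,d\kappa_0^i)$-problem $A_{\bb,\bpi}$. The root gets $A$. At a node of level $i<L$, apply Theorem~\ref{thm:round} with the active set $\cA_{\bpi}$ of Lemma~\ref{lem:few}. Its hypotheses hold, because $d\kappa_0^i\le2^{0.03r_i}$ by \eqref{eq:degree}, and $dG^{i+1}$ divides $N$. We obtain a function $\Loc_{\bb,\bpi}$ and one problem for each child. We let these problems ignore the appended zeros. None of these objects depends on the data.

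\medskip\noindent{\bf Preprocess:} Given $x$, store
\begin{enumerate}
\item the share $\Sh^{dG^i}_z(x)$, for every level $i<L$ and every seed $z\in Z$;
\item the value $A_{\bb,\bpi}(y',x)$, for every leaf $(\bb,\bpi)$ and every $y'\in\{0,1\}^{\kappa_LhR}$.
\end{enumerate}

\noindent{\bf Query:} Given $y$, compute all subqueries.
\begin{enumerate}
\item For every level $i<L$, collect the distinct seeds $z$ that occur as an active seed of some subquery at that level. Read $\Sh^{dG^i}_z(x)$ once for each of them, and evaluate $\Loc_{\bb,\bpi}$ at all nodes of the level.
\item For every leaf, read $A_{\bb,\bpi}(y_{\bb,\bpi},x)$.
\end{enumerate}
Output the sum of the values at all nodes. The addresses read depend only on $y$.

\medskip\noindent{\bf Correctness:} By Theorem~\ref{thm:round}, at every internal node, $A_{\bb,\bpi}(y_{\bb,\bpi},x)$ equals the value of $\Loc_{\bb,\bpi}$ plus the corresponding quantities at the children. Unrolling this from the root shows that the output is $A(y,x)$.

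\medskip\noindent{\bf Space:} There are $L\,2^{hR}$ shares, each of length at most $N$. There are at most $PG^L$ leaves, each with a table of size $2^{\kappa_LhR}$.

\medskip\noindent{\bf Query time:} Fix a level $i<L$. There are at most $P$ sequences $\bpi$ and at most $\kappa_0$ indices $t\in\cA_{\bpi}$. By Lemma~\ref{lem:few}, each such pair contributes at most $2^{R/2}$ distinct seeds. By \eqref{eq:sharesize}, each seed costs at most $N/2^R$ probes. Each leaf costs one more probe.
\end{proof}

\section{Data structure for every predicate}\label{sec:main}

It remains to choose the parameters of Theorem~\ref{thm:reduction}.

\begin{theorem}[Data structure for arbitrary sums]\label{thm:main}
Let $c\ge2$ and $L\ge1/\eta$ be integer constants. Let $d=n^{o(1)}$, let $|\Y|\le n^c$, and let $\F$ be a prime field of size $n^{O(1)}$. For any functions $f_1,\dots,f_n:\{0,1\}^d\times\Y\to\F$, there is a deterministic, non-adaptive cell-probe data structure with the following guarantees.
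\begin{itemize}
\item {\bf Preprocess:} Given $x_1,\dots,x_n\in\{0,1\}^d$, it uses space
\[
s=O\Big(d\,n^{1+\frac1{512L}}+n^{\frac12+2c(1-\eta)^L}\Big).
\]
\item {\bf Query:} Given $y\in\Y$, it outputs $\sum_{i=1}^nf_i(x_i,y)$ in query time
\[
t_q=O\Big(d\,n^{1-\frac1{2^{26}L}}\Big).
\]
\end{itemize}
The bounds hold for all sufficiently large $n$, with hidden factors that depend only on $c$ and $L$.
\end{theorem}

\begin{proof}
Let $\kappa_0=1024cL$. Let $R$ be the largest multiple of $10\kappa_0^L$ that is at most
\[
R^*=\frac{\log n}{512hL},
\]
and let $r_0=R/\kappa_0^L$. Then $R=R^*-O(1)$, and $P=O(1)$. Since $r_0=\Omega(\log n)$ and $d=n^{o(1)}$, condition \eqref{eq:degree} holds for large $n$. For large $n$ we also have $R\ge R^*/2$. So $\kappa_0hR\ge c\log n$, and we can encode the queries by distinct strings of $\kappa_0hR$ bits. We set every $f_i$ to zero on the unused strings.

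We have $G^L=2^{16RL}\le n^{1/(32h)}\le n^{1/4}$. Add fewer than $G^L$ dummy points, with the zero function, so that $G^L$ divides the number of points. The data now has $N\le2nd$ bits. For each query, $f_i(\cdot,y)$ is a multilinear polynomial of degree at most $d$ in the bits of $x_i$. So $\sum_if_i(x_i,y)$ is a $(\kappa_0hR,d,d)$-problem, and Theorem~\ref{thm:reduction} applies.
\begin{itemize}
\item {\bf Query time:} We have $2^{R/2}=\Omega(n^{1/(1024hL)})$ and $1024h=2^{26}$. So
\[
t_q=O\big(d\,n^{1-1/(2^{26}L)}+n^{1/4}\big)=O\big(d\,n^{1-1/(2^{26}L)}\big).
\]
\item {\bf Space:} We have $2^{hR}\le n^{1/(512L)}$, which bounds the space for the shares. By \eqref{eq:kappa},
\[
\kappa_LhR\le\big(1024cL(1-\eta)^L+128L\big)\frac{\log n}{512L}=\Big(2c(1-\eta)^L+\frac14\Big)\log n.
\]
Together with $G^L\le n^{1/4}$, this bounds the space for the leaves. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:informal}]
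Round $c$ up to an integer. Let $\F$ have prime order in $(n,2n]$ and let $f_i=f$, so that the sum in $\F$ determines the count \eqref{eq:count}. Take $L=\lceil\ln(4c)/\eta\rceil=O(\log c)$. Then $L\ge1/\eta$ and $2c(1-\eta)^L\le1/2$. Since $d=n^{o(1)}$, Theorem~\ref{thm:main} gives $s=O(n^{1.01})$ and, for large $n$, $t_q\le n^{1-1/(2^{27}L)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
{\bf Partial Match.} There are $3^{c\log n}\le n^{2c}$ queries, so Theorem~\ref{thm:informal} applies.

{\bf Nearest neighbors.} Let $d=c\log n$. For each query $y$, sort the whole universe $\{0,1\}^d$ by distance from $y$, breaking ties in a fixed way. For $\rho\in[2^d]$, let $f(x,(y,\rho))=1$ if $x$ is among the first $\rho$ elements. This predicate has $n^{2c}$ queries. Binary search with $O(\log n)$ counting queries finds the least $\rho$ whose count is at least $j$. The $\rho$-th element of the sorted universe is then a $j$-th nearest data point.

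{\bf Simplex range counting.} A point has $O(\log n)$ bits, and there are at most $n^{aD(D+1)}$ simplices with vertices in the grid. Apply Theorem~\ref{thm:informal} with $c=aD(D+1)$.
\end{proof}

\end{document}
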